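\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Sharp fluctuation and wandering exponents\\ for some Brownian polymers\\ in a correlated environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $d$-dimensional Brownian polymer in a Gaussian environment which is white in time, and whose spatial covariance decays like $|x|^{-\theta}$. It was predicted in the 1980s that, when the decay is slow, the path wanders on the scale $t^{3/(4+\theta)}$ and the free energy fluctuates on the scale $t^{(2-\theta)/(4+\theta)}$. We prove both statements up to multiplicative constants, in every dimension and at every positive temperature, for $\theta$ in an interval $(0,\theta_d]$. For faster decay, including finite range, we show that the classical upper bounds $3/4$ and $1/2$ on the two exponents are not attained. The proof discretizes the path on a mesh adapted to the unknown size of the fluctuations, and shows that a bound on that size improves itself.
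\end{abstract}

\section{Introduction}

\subsection{Background, model, and motivation}

A directed polymer in a random medium is expected to leave the diffusive scale in search of favorable regions. Two exponents describe this effect. A polymer of length $t$ should travel a distance $t^{\xi}$, and the logarithm of its partition function should fluctuate by $t^{\chi}$. Computing $\xi$ and $\chi$ is a central problem of the subject. It has been solved for some exactly solvable models in one space dimension (see e.g.\ \cite{BQS,Se}), while for most other models the known upper and lower bounds are far apart.

\vspace{0.3cm}

We work with the model whose free energy at low temperature was studied by Cadel, Tindel and Viens \cite{CTV}. Let $b$ be a Brownian motion in $\R^d$ started at $0$, with law $P_b$ and expectation $E_b$. On another probability space, with probability $\PP$ and expectation $\E$, let $\cM$ be a white noise on $\R\times\R^d$. Given a real function $\phi\in L^2(\R^d)$, the environment is
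\[
W(ds,x)=\int_{\R^d}\phi(x-y)\,\cM(ds,dy).
\]
Thus $\E[W(t,x)W(s,y)]=(t\wedge s)\,Q(x-y)$, where $Q(x)=\int\phi(x+y)\phi(y)\,dy$. Every covariance with a spectral density can be written in this way. For $\beta>0$, the energy, the partition function and the polymer measure are
\[
\cH_t(b)=\int_0^tW(ds,b_s),\qquad Z_t=E_b\big[e^{\beta\cH_t(b)}\big],\qquad dG_t=\frac{e^{\beta\cH_t(b)}}{Z_t}\,dP_b .
\]
We write $\la\cdot\ra_t$ for the mean under $G_t$, and $p(\beta)=\lim t^{-1}\E[\log Z_t]$.

Suppose that $Q(x)$ decays like $|x|^{-\theta}$. A displacement $r$ costs $r^2/t$, and the part of the medium which varies on the scale $r$ offers an energy of order $(tr^{-\theta})^{1/2}$. Equating the two gives the \emph{Flory exponents}
\begin{equation}\label{flory}
\xi(\theta)=\frac{3}{4+\theta},\qquad \chi(\theta)=\frac{2-\theta}{4+\theta}=2\xi(\theta)-1 .
\end{equation}
Kardar \cite{Ka} and Medina, Hwa, Kardar and Zhang \cite{MHKZ} predicted that these values are exact for slowly decaying correlations. In dimension one, the predicted range is $\theta\le 1/2$.

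\vspace{0.3cm}

The closest rigorous work is that of Lacoin \cite{La}. He proved the lower bound $\xi\ge 3/(4+\theta)$ for $\theta<\min(2,d)$, the upper bound $\xi\le3/4$, and a lower bound on the variance with exponent $1-3\theta/4$. Earlier, the bound $3/4$ had been obtained in discrete time by M\'ejane \cite{Me}, and superdiffusivity in dimension one by Petermann and by Bezerra, Tindel and Viens \cite{BTV}.

The value $3/4$ comes from Gaussian concentration, which gives $\chi\le1/2$. Since $\chi(\theta)<1/2$ for every $\theta>0$, a proof of (\ref{flory}) has to beat that bound by a power of $t$. The method of Benjamini, Kalai and Schramm \cite{BKS}, adapted to lattice polymers in \cite{AZ}, gains only a logarithm. Flory exponents are known in media where $\chi>1/2$, so that this obstacle is absent. Examples are certain Poissonian potentials \cite{La2}, and potentials which are Brownian or fractional Brownian in space \cite{DEP,OPW}. Wandering exponents have also been computed in the limit of infinite dimension \cite{BK}. A polynomial gain in the variance, without identification of the exponent, is due to Basu, Sidoravicius and Sly \cite{BSS2} for rotationally invariant first passage percolation in the plane. To our knowledge, (\ref{flory}) has not been established for any $\theta>0$ in any finite dimension.

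\subsection{Summary of results}

Our upper bounds require that, for some $\alpha\in(0,1]$, $\theta>0$ and $c_1<\infty$,
\begin{equation}\label{H1}
Q(0)-Q(x)\le c_1|x|^{2\alpha}\quad(x\in\R^d),\qquad \int_{|y|\ge R}\phi(y)^2dy\le c_1R^{-\theta}\quad(R\ge1).
\end{equation}
For the lower bounds we also ask that, for some $c_0>0$,
\begin{equation}\label{H2}
c_0(1+|x|)^{-\theta}\le Q(x)\le c_1(1+|x|)^{-\theta}\qquad(x\in\R^d).
\end{equation}

\begin{theorem}\label{thm:sharp}
For each $d\ge1$ there is a number $\theta_d\in(0,1/2]$, depending only on $d$, with the following property. Assume (\ref{H1}) and (\ref{H2}) with $0<\theta\le\theta_d$, and let $\beta>0$. Then there are constants $0<C_0<C_1<\infty$ such that, for all $t\ge1$:
\begin{enumerate}
\item $C_0\,t^{2\chi(\theta)}\le\Var(\log Z_t)\le C_1\,t^{2\chi(\theta)}$;
\item $C_0\,t^{2\xi(\theta)}\le\E\la|b_t|^2\ra_t\le\E\big\la\sup_{s\le t}|b_s|^2\big\ra_t\le C_1\,t^{2\xi(\theta)}$.
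\end{enumerate}
\end{theorem}

The upper bounds come with exponential tails, and do not need (\ref{H2}).

\begin{theorem}\label{thm:upper}
Assume (\ref{H1}) for some $\theta>0$, and let $\beta>0$. Set $\chi=\chi(\theta\wedge\theta_d)<1/2$ and $\xi=\xi(\theta\wedge\theta_d)<3/4$. There is $c>0$ such that, for all $t\ge1$ and $u\ge0$,
\[
\PP\big(|\log Z_t-tp(\beta)|>u\,t^{\chi}\big)\le2e^{-cu},\qquad
\E\Big[G_t\Big(\sup_{s\le t}|b_s|>u\,t^{\xi}\Big)\Big]\le2e^{-cu}.
\]
\end{theorem}

Theorem \ref{thm:upper} covers in particular every smooth $\phi$ with compact support. Up to a deterministic term, $\log Z_t$ has the law of the Cole--Hopf solution at $(t,0)$ of the KPZ equation driven by $\beta W$, with flat initial condition. So Theorem \ref{thm:sharp} also identifies the growth exponent of that equation, which is the setting of \cite{MHKZ}. We stress that our $\theta_d$ is very small: we do not reach the whole range of $\theta$ in which (\ref{flory}) is predicted.

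Both hypotheses hold for $\phi(x)=(1+|x|^2)^{-(d+\theta)/4}$, $0<\theta<1$. They also hold for $Q(x)=(1+|x|^2)^{-\theta/2}$. Indeed, the spectral density $f$ of this covariance is a multiple of $|k|^{-\nu}K_\nu(|k|)$, where $\nu=(d-\theta)/2$ and $K_\nu$ is the modified Bessel function. It satisfies $\|\sqrt f(\cdot+h)-\sqrt f\|_{L^2}^2=O(|h|^\theta)$, and (\ref{H1}) follows from Plancherel's identity by averaging over $|h|\le1/R$.

\vspace{0.3cm}

We now describe the method and its sources. The upper bounds of \cite{CTV}, which build on \cite{CM,FV}, replace the Brownian path by a lattice path on a tuned mesh. Lattice paths are sorted by their number of jumps, and the supremum of the energy in each class is weighed against the cost of that class under $P_b$. We apply this scheme one level higher. The role of the Gaussian increments is played by the free energies of time slabs of length $t$. If these fluctuate by at most $\sigma$, we choose the mesh $\sqrt{t\sigma}$. The scheme then shows that a polymer crossing $K$ slabs behaves like a lattice path with $O(K)$ steps and weights of order $\sigma$, with constants which do not depend on $t$, $\beta$ or $\phi$.

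On this coarse lattice we use the averaging idea of \cite{BKS} to bound the fluctuations over $K$ slabs by $\delta\sqrt K\sigma$, with $\delta$ small. A fixed gain at every scale amounts to a gain in the exponent. The improvement stops when the correlations beyond one mesh size are no longer negligible, and this happens precisely at the Flory exponent.

The principle that constant gains compound over scales is also behind \cite{BSS2}. The chaining and extension arguments in Lemma \ref{lem:sup} come from \cite{BSS1}. Lemma \ref{lem:greedy} is in the spirit of the theory of greedy lattice paths \cite{CGGK,Ma}. Shear invariance is a standard tool for this model \cite{Me,La}, and the control of the mean by the random fluctuations goes back to Alexander \cite{Al}. The covariance argument for the lower bounds is close to one in \cite{La}.

\vspace{0.3cm}

Section 2 collects preliminary facts. Section 3 studies a single time slab, and Section 4 a succession of slabs. The two theorems are proved in Section 5.

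The dependence of the constants is essential here. Until Section \ref{sec:lower}, the letters $C,c$ denote positive constants which depend \emph{only on $d$}, and may vary from line to line. Further dependence is shown by a subscript. We absorb $\beta$ into $\phi$, so that $\beta=1$, and $C_\phi$ may depend on $\phi$ and on the parameters in (\ref{H1}).

\section{Preliminaries; point-to-point partition functions}

For a random variable $V$, set $\|V\|=\sup_{p\ge1}\|V\|_p/p$. This norm is equivalent to the exponential Orlicz norm. The symbol $\Xi$ stands for a nonnegative random variable with $\|\Xi\|\le C$, which may also vary from line to line. If $\|V_n\|\le1$ for all $n\ge1$, then
\begin{equation}\label{union}
|V_n|\le\Xi+C\log(n+1)\quad\mbox{for all }n,
\end{equation}
as one sees by taking $\Xi=C\log(1+\sum_nn^{-2}e^{|V_n|/C})$.

We shall use three published inequalities. Let $f\in L^2$ be a function of independent variables. Let $f^{(i)}$ be its value when the $i$-th variable is replaced by an independent copy, and let $\E'$ denote the expectation over the copies.

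\vspace{0.2cm}
\noindent\textbf{(1)} Set $V^+=\sum_i\E'[(f-f^{(i)})_+^2]$. The Efron--Stein inequality and its extension by Boucheron, Bousquet, Lugosi and Massart \cite{BBLM} state that
\begin{equation}\label{ES}
\Var f\le\E V^+,\qquad \|(f-\E f)_+\|_p\le C\sqrt p\,\big\|\sqrt{V^+}\big\|_p\quad(p\ge2).
\end{equation}

\noindent\textbf{(2)} Suppose that there are countably many variables, and that each takes each of its values with probability at least $\pi>0$. Then
\begin{equation}\label{FS}
\Var f\cdot\log\frac{\Var f}{\sum_i\|f-f^{(i)}\|_1^2}\le C_\pi\sum_i\|f-f^{(i)}\|_2^2 .
\end{equation}
This is the inequality of Falik and Samorodnitsky \cite{FS} (see also \cite{BR}), combined with the logarithmic Sobolev inequality on a finite probability space.

\vspace{0.2cm}
\noindent\textbf{(3)} If $f$ is a convex function of a standard Gaussian vector, Paouris and Valettas \cite{PV} show that
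\begin{equation}\label{PV}
\PP\big(f<\E f-u\sqrt{\Var f}\big)\le e^{-cu^2}\qquad(u>1).
\end{equation}
The constant is absolute. By conditioning on finitely many coordinates, the inequality extends to convex functionals of $\cM$.

\vspace{0.3cm}

For $s<t$, let $E^{x,y}_{s,t}$ be the expectation for the Brownian bridge from $(s,x)$ to $(t,y)$. Define
\[
X_{s,t}(x,y)=\log E^{x,y}_{s,t}\Big[e^{\int_s^tW(du,b_u)}\Big]-\lambda(t-s),\qquad
L_{s,t}(x,y)=X_{s,t}(x,y)-\frac{|x-y|^2}{2(t-s)},
\]
where $\lambda$ is a constant chosen below. For $s<u<t$, the Markov property gives
\begin{equation}\label{CK}
e^{X_{s,t}(x,y)}=E^{x,y}_{s,t}\Big[e^{X_{s,u}(x,b_u)+X_{u,t}(b_u,y)}\Big].
\end{equation}

For a deterministic continuous path $a$, the \emph{sheared environment} $W^a(du,x)=W(du,x+a_u)$ has the same law as $W$. Taking $a$ affine, we see that $X_{s,t}$ is a stationary field on $\R^{2d}$. By (\ref{CK}) and Jensen's inequality, $m(t)=\E X_{0,t}(0,0)$ is superadditive, and $0\le m(t)+\lambda t\le Q(0)t/2$. We may therefore choose $\lambda$ so that $m(t)/t\to0$. Then
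\begin{equation}\label{tele}
0\le-m(t)=\sum_{k\ge0}2^{-k-1}\big[m(2^{k+1}t)-2m(2^kt)\big].
\end{equation}
It will turn out that $\lambda=p(\beta)$. Write $\bar X=X-\E X$. Since $E^{0,0}_{0,2t}[e^{|b_t|^2/(2t)}]=2^{d/2}$, relation (\ref{CK}) also yields
\begin{equation}\label{double}
m(2t)-2m(t)\le d+\E\sup_x\Big[\bar X_{0,t}(0,x)+\bar X_{t,2t}(x,0)-\frac{|x|^2}{2t}\Big].
\end{equation}

\begin{lemma}\label{lem:rough}
Let $T\ge2$.
\begin{enumerate}
\item For $1\le t\le T$, the field $X_{0,t}$ has a continuous version, and
\[
\Big\|\sup\big\{|X_{0,t}(z)-X_{0,t}(z')|:\ z,z'\in[-2T,2T]^{2d},\ |z-z'|\le T^{-2/\alpha}\big\}\Big\|\le C_\phi\log T.
\]
If $1\le t\le4$, the supremum of $|X_{0,t}|$ on $[-T,T]^{2d}$ obeys the same bound.
\item If $u-s$ and $t-u$ belong to $[1,T]$, there is a random variable $V$ with $\|V\|\le C_\phi\log T$ such that, for all $x,x',y\in[-T,T]^d$,
\begin{equation}\label{triangle}
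L_{s,t}(x,y)\ge L_{s,u}(x,x')+L_{u,t}(x',y)-V.
\end{equation}
\item For all $t\ge1$, we have $\|X_{0,t}(0,0)\|\le C_\phi t^{2/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a centered Gaussian energy $\mathcal G(b)$ with variance at most $v$ for every path, put $\Phi(\mathcal G)=\log E^z_{0,t}[e^{\mathcal G(b)}]$. Jensen's inequality and Gaussian concentration give
\begin{equation}\label{gauss}
0\le\E\Phi(\mathcal G)\le v/2,\qquad\|\Phi(\mathcal G)-\E\Phi(\mathcal G)\|\le C\sqrt v .
\end{equation}
Let $\varepsilon=|z-z'|^\alpha\le1$, and let $a$ be affine with $(a_0,a_t)=z'-z$. By (\ref{H1}), the energy $\mathcal G(b)=\cH_t(b)+\varepsilon^{-1}[\cH_t(b+a)-\cH_t(b)]$ has variance at most $C_\phi t$. The convexity of $\Phi$ gives
\[
X_{0,t}(z')-X_{0,t}(z)\le\varepsilon\,[\Phi(\mathcal G)-\Phi(\cH_t)].
\]
Exchanging $z$ and $z'$, we get $\|X_{0,t}(z)-X_{0,t}(z')\|\le C_\phi t|z-z'|^\alpha$. By dyadic chaining, the $\alpha/2$-H\"older constant of $X_{0,t}$ on a cube of side $2$ has norm at most $C_\phi t$. Covering by such cubes and using (\ref{union}) proves the first item.

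For the second item, restrict the expectation in (\ref{CK}) to $|b_u-x'|\le T^{-2/\alpha}$. On this ball the quadratic terms of the heat kernels vary by at most $C$, and the fields are controlled by the first item. The volume of the ball and the normalizations of the kernels contribute at most $C_\phi\log T$.

Finally, apply the first item with $T=2t$, and (\ref{gauss}) at the points of a net. The supremum of $|\bar X_{0,t}|$ on a unit cube then has norm at most $C_\phi\sqrt t\log(2t)$. By (\ref{union}), the right-hand side of (\ref{double}) is at most $C_\phi\sqrt t\log^2(2t)$. The third item follows from (\ref{tele}) and (\ref{gauss}).
\end{proof}

\section{Estimates of the free energy: one time slab}

Condition (\ref{H1}) remains true when $\theta$ is decreased, so we may assume $\theta\le1/2$. Then $\chi=\chi(\theta)$ lies in $[1/3,1/2)$. In this section and the next, we suppose that for some $M\ge1$ and $\kappa\in[0,1]$,
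\begin{equation}\label{S}
\|X_{0,t}(0,0)\|\le\sigma_t:=M\max(t^\chi,\kappa t^{2/3})\quad\mbox{for all }t\ge1 .
\end{equation}
When $\kappa>0$, this holds for some $M$ by Lemma \ref{lem:rough}. Our aim is to show that a large $M$ can be replaced by $M/2$. The phrase \emph{for $M$ large} refers to a threshold which may depend on $\phi$ and on the parameters already fixed, but never on $t$ or $\kappa$.

The mesh associated with the time scale $t$ is $r_t=\sqrt{t\sigma_t}$. For $1\le u\le t$,
\begin{equation}\label{scales}
(u/t)^{2/3}\le\sigma_u/\sigma_t\le(u/t)^{\chi}\le(u/t)^{1/3},\qquad u/t\le r_u/r_t\le1 .
\end{equation}
The correlations beyond one mesh size are measured by
\begin{equation}\label{rho}
\rho_t:=\frac t{\sigma_t^2}\int_{|y|\ge r_t}\phi(y)^2dy\le C_\phi M^{-2}\,t^{1-\theta/2-\chi(2+\theta/2)}=C_\phi M^{-2}.
\end{equation}
The power of $t$ vanishes precisely because $\chi$ is the Flory exponent.

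Fix $t\ge1$, write $\sigma=\sigma_t$ and $r=r_t$, and set
\[
Y(z)=\sigma^{-1}X_{0,t}(rz)\quad(z\in\R^{2d}),\qquad\square=[0,1]^{2d}.
\]
We show that $Y$ is locally bounded, equicontinuous and almost local, uniformly in all the parameters.

\subsection{Bounds on the field and on the path}

\begin{lemma}\label{lem:sup}
For $M$ large and all $t\ge1$, we have $\|\sup_\square|Y|\,\|\le C$.
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:rough} with $T=4t\sigma\le4\sigma^4$. For $M$ large, any error of size $C_\phi\log^2T$ is at most $\sigma$. This settles the case $t\le4$, so let $t>4$.

\vspace{0.2cm}
\noindent\textit{Step 1: Lower bound.} Set $u_k=2^{-k}t$ for $1\le k\le n$, where $u_n\in[1,2)$. Given $x\in[0,r]^d$, put $x_1=0$, and for $k\ge2$ let $x_k$ be a point of $r_{u_k}\Z^d$ nearest to $x$. Apply (\ref{triangle}) along the points
\[
(0,x),\ (u_n,x_n),\ (u_{n-1},x_{n-1}),\ \ldots,\ (u_1,0).
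\]
The segment between the times $u_{k+1}$ and $u_k$ has displacement at most $Cr_{u_k}$, hence quadratic cost at most $C\sigma_{u_k}$. As $x$ varies, it takes at most $C^k$ positions. By (\ref{S}) and (\ref{union}), the maximum of $|L|$ over these positions has norm at most $Ck\sigma_{u_k}\le Ck2^{-k/3}\sigma$.

The first segment contributes at most $C\sigma+C_\phi\log T$, and the errors in (\ref{triangle}) add up to at most $C_\phi\log^2T$. We treat $[t/2,t]$ symmetrically and join the two halves at $(t/2,0)$. This gives $X_{0,t}\ge L_{0,t}\ge-\sigma\Xi$ on $[0,r]^{2d}$.

\vspace{0.2cm}
\noindent\textit{Step 2: Upper bound.} Two applications of (\ref{triangle}) show that, for $x,y\in[0,r]^d$,
\[
L_{0,t}(x,y)\le L_{-t,2t}(0,0)-L_{-t,0}(0,x)-L_{t,2t}(y,0)+\sigma\Xi .
\]
The first term is controlled by (\ref{S}), and the next two by Step 1. Since $X_{0,t}\le L_{0,t}+C\sigma$ on this cube, the lemma follows.
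\end{proof}

Let $\la\cdot\ra^z$ denote the polymer measure built on the bridge over $[0,t]$ with endpoints $rz$. The deviation of a path from its chord is
\[
\osc=r^{-1}\sup_{s\le t}\big|b_s-b_0-\tfrac st(b_t-b_0)\big| .
\]

\begin{lemma}\label{lem:osc}
For $M$ large there is a function $U\ge1$ of the noise in $[0,t]\times\R^d$, with $\|U\|\le C$, such that $\sup_\square|Y|\le U$ and, for each $z\in\square$, almost surely,
\begin{equation}\label{osc}
\la e^{c\,\osc}\ra^z\le e^{U}.
\end{equation}
In particular $\la\osc^q\ra^z\le C_qU^q$ for all $q\ge1$.
\end{lemma}

\begin{proof}
Let $g$ be a Haar function of generation $j\ge0$ on $[0,t]$, with mean zero and $L^2$ norm one, multiplied by a signed coordinate vector. There are $2d\cdot2^j$ such functions. The path $a_s=\sqrt\sigma\int_0^sg$ vanishes at $0$ and at $t$. Denote by $Y^g$ the field $Y$ in the environment $W^a$. The Cameron--Martin formula gives
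\[
\big\la e^{\sqrt\sigma\int g\cdot db}\big\ra^z=\exp\Big(\sigma\big[\tfrac12+Y^g(z)-Y(z)\big]\Big).
\]
Each $Y^g$ has the law of $Y$. By Lemma \ref{lem:sup} and (\ref{union}), the bracket is at most $\Xi+C(j+1)$, simultaneously for all $g$ and all $z\in\square$.

Let $B_j$ be the maximum of $\sigma^{-1/2}\int g\cdot db$ over generation $j$. As $\sigma\ge1$, Jensen's inequality and a sum over $g$ yield $\la e^{B_j}\ra^z\le e^{\Xi+C(j+1)}$. The Schauder expansion of $b$ gives $\osc\le C\sum_j2^{-j/2}B_j$. Now (\ref{osc}) follows from H\"older's inequality with weights proportional to $2^{-j/2}$.
\end{proof}

\subsection{Continuity and locality}

\begin{lemma}\label{lem:cont}
Given $\varepsilon>0$, there are $h>0$ and $t_0$, depending only on $d$ and $\varepsilon$, such that for $M$ large and $t\ge t_0$,
\[
\E\sup\big\{|Y(z)-Y(z')|:\ z,z'\in\square,\ |z-z'|_\infty\le h\big\}\le\varepsilon .
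\]
\end{lemma}

\begin{proof}
Take $\eta\in(0,1/4)$ and suppose that $u=\eta t\ge1$. We apply Lemma \ref{lem:sup} at the scale $u$. With (\ref{union}) and (\ref{scales}), it gives, for all $\zeta\in\R^{2d}$,
\[
\frac{|X_{0,u}(r\zeta)|+|X_{t-u,t}(r\zeta)|}{\sigma}\le\eta^{1/3}\Big(\Xi+C\log\big(2+|\zeta|/\eta\big)\Big)\le C\eta^{1/4}(\Xi+1+|\zeta|).
\]
Let $q_z$ be the density of $\zeta=(b_u,b_{t-u})/r$ under the bridge with endpoints $rz$. For $z,z'\in\square$, the explicit Gaussian formula shows that
\[
|\log q_{z'}(\zeta)-\log q_z(\zeta)|\le C\sigma\eta^{-1}|z-z'|(1+|\zeta|).
\]
Now decompose both partition functions at the times $u$ and $t-u$. The middle factor $e^{X_{u,t-u}(r\zeta)}$ is the same for $z$ and $z'$. Jensen's inequality under $\la\cdot\ra^z$ therefore gives
\[
Y(z)-Y(z')\le C\big(\eta^{1/4}+\eta^{-1}|z-z'|\big)\big(\Xi+1+\la|\zeta|\ra^z\big).
\]
By Lemma \ref{lem:osc}, we may replace $\la|\zeta|\ra^z$ by $CU$. The resulting bound holds for rational $z,z'$, hence everywhere by continuity. It remains to choose $\eta$ small, and then $h$.
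\end{proof}

\begin{lemma}\label{lem:local}
Given $\varepsilon>0$, there is $A$, depending only on $d$ and $\varepsilon$, such that the following holds for $M$ large. For each $z=(x,y)\in\R^{2d}$, let $N_z$ be the set of points within distance $(A+1)r$ of the segment $[rx,ry]$. There is a function $\hat Y(z)$ of the noise in $[0,t]\times N_z$ such that
\[
\PP\big(|Y(z)-\hat Y(z)|>\varepsilon\big)\le\varepsilon .
\]
\end{lemma}

\begin{proof}
Define $Y^A(z)$ like $Y(z)$, with the indicator of $\{\osc\le A\}$ inserted in the partition function. By (\ref{osc}) and stationarity, the polymer gives mass at least $1/2$ to this event, except with probability $Ce^{-cA}$. In that case $0\le Y(z)-Y^A(z)\le1/\sigma$.

Let $\hat Y(z)$ be the conditional expectation of $Y^A(z)$ given the noise in $[0,t]\times N_z$. The derivative of $\sigma Y^A(z)$ with respect to $\cM(ds,dy')$ is $\la\phi(b_s-y')\mid\osc\le A\ra^z$. Under this conditioning, $|b_s-y'|\ge r$ whenever $y'\notin N_z$. The Gaussian Poincar\'e inequality thus yields $\E[(Y^A(z)-\hat Y(z))^2]\le\rho_t$, and we conclude by (\ref{rho}).
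\end{proof}

\section{Estimates of the free energy: many time slabs}

The purpose of this section is the following gain over the diffusive bound.

\begin{proposition}\label{prop:gain}
Given $\delta>0$, there are $K$ and $t_0$, depending only on $d$ and $\delta$, such that under (\ref{S}), for $M$ large and $t\ge t_0$,
\[
\|X_{0,Kt}(0,0)-m(Kt)\|\le\delta\sqrt K\,\sigma_t .
\]
\end{proposition}

\subsection{The discretized path}

Let $K\ge d$ be an even integer. For $1\le i\le K$, call $((i-1)t,it]\times\R^d$ the $i$-th slab. Let $Y_i$ and $\osc_i$ be the analogues of $Y$ and $\osc$ in this slab. For $\n\in\Z^{2d}$, let $U_i(\n)$ be the variable given by Lemma \ref{lem:osc} for the cube $\n+\square$. To a path started at the origin we attach
\[
\gamma_i=\frac{b_{it}}r,\qquad\Delta_i=\gamma_i-\gamma_{i-1},\qquad\n_i=(\lfloor\gamma_{i-1}\rfloor,\lfloor\gamma_i\rfloor),\qquad\cE=K+\sum_{i=1}^K|\Delta_i|^2 .
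\]
The discretized path $(\lfloor\gamma_i\rfloor)_{i\le K}$ makes at most $C\cE$ unit jumps. When their arguments are omitted, $Y_i$ and $U_i$ mean $Y_i(\gamma_{i-1},\gamma_i)$ and $U_i(\n_i)$.

\begin{lemma}\label{lem:greedy}
Let $V_i(\n)\ge0$ satisfy $\|V_i(\n)\|\le C$, and assume that the fields $V_1,\ldots,V_K$ are independent. Then, simultaneously for all paths started at the origin and all $q\ge2$,
\[
\sum_{i=1}^KV_i(\n_i)\le CK\log\frac{e\cE}K+\Xi,\qquad\sum_{i=1}^KV_i(\n_i)^q\le C_q(\cE+\Xi^q).
\]
\end{lemma}

\begin{proof}
For $j\ge0$ and $1\le k\le K$, let $\mathcal T_{j,k}$ be the set of all families $(i,\n_i)_{i\in S}$ with $|S|=k$ which arise from a path with $\cE\le2^jK$. There are at most $(eK/k)^k$ choices for $S$. List the $2k$ lattice points in chronological order after the origin. Their successive differences form a vector of $\Z^{2dk}$ with $\ell^1$ norm at most $C2^jK$. Hence $|\mathcal T_{j,k}|\le(e2^jK/k)^{Ck}$.

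For a fixed family, independence gives $\E\exp(c\sum_{i\in S}V_i(\n_i))\le2^k$. So, if $C'$ is large enough, the variable
\[
\sum_{j,k}\big(e2^jK/k\big)^{-C'k}\sum_{\mathcal T_{j,k}}\exp\Big(c\sum_{i\in S}V_i(\n_i)\Big)
\]
has mean at most $1$. Taking logarithms, we obtain, for all paths and all $S$ of size $k$,
\[
\sum_{i\in S}V_i(\n_i)\le Ck\log(e\cE/k)+\Xi .
\]
The case $k=K$ is the first claim. Moreover, the $k$-th largest of the numbers $V_i(\n_i)$ is at most $C\log(e\cE/k)+\Xi/k$. Summing the $q$-th powers over $k\le K\le\cE$ gives the second claim.
\end{proof}

We shall need a family of sheared polymers. For $v\in\R^d$, let $a^v_s=rv\min(s/t,K-s/t)$, which is affine on each slab. Let $P^v$ be the law of $b+a^v$, where $b$ is the bridge from $(0,0)$ to $(Kt,0)$, and let $E^v$ be its expectation. Set
\begin{equation}\label{Fv}
F^v=\frac1\sigma\log E^v\big[e^{\cH_{Kt}(b)-\lambda Kt}\big]=\frac1\sigma\log E^v\Big[\exp\Big(\sigma\sum_{i=1}^KY_i\Big)\Big].
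\end{equation}
The corresponding polymer measure is denoted by $\la\cdot\ra_v$, and we drop the index when $v=0$. All the $F^v$ have the law of $F=X_{0,Kt}(0,0)/\sigma$. Given $(\gamma_i)$, the pieces of the path under $\la\cdot\ra_v$ are point-to-point polymers, to which Lemma \ref{lem:osc} applies.

\begin{lemma}\label{lem:energy}
For $M$ large and each $|v|\le1$, we have $|F^v|+\la\cE\ra_v\le C(K+\Xi)$. Moreover,
\begin{equation}\label{diffusive}
\Var F\le CK,\qquad\|(F-\E F)_+\|_p\le C\min\big(\sqrt{pK}+p^{3/2},\,K+p\big)\quad(p\ge2).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:greedy}, every path satisfies $\sum_i|Y_i|\le\cE/16+CK+\Xi$. Under $P^v$, the variable $\sigma\sum_i|\Delta_i-E^v\Delta_i|^2$ is chi-square with $d(K-1)$ degrees of freedom, and $|E^v\Delta_i|\le1$. Therefore $E^v[e^{\sigma\cE/8}]\le e^{C\sigma K}$.

Inserting these bounds in (\ref{Fv}), with Jensen's inequality for the lower bound, gives $|F^v|\le C(K+\Xi)$. It follows that $\la e^{\sigma\cE/16}\ra_v\le e^{C\sigma(K+\Xi)}$, which bounds $\la\cE\ra_v$.

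Suppose now that $Y_i$ is replaced by another field $Y_i'$, and call $F^{(i)}$ the new value of $F$. Then
\begin{equation}\label{change}
e^{\sigma(F^{(i)}-F)}=\big\la e^{\sigma(Y_i'-Y_i)}\big\ra,\qquad\mbox{so that}\qquad F-F^{(i)}\le\la Y_i-Y_i'\ra .
\end{equation}
When $Y_i'$ is an independent copy, Lemma \ref{lem:greedy} yields $V^+\le2\la\sum_iU_i^2\ra+CK\le C(K+\Xi^2)$. Relation (\ref{diffusive}) follows from (\ref{ES}) and from the bound on $|F|$.
\end{proof}

\subsection{Upper bound for the variance}

\begin{proposition}\label{prop:var}
Let $\varepsilon\in(0,1/2)$. There is $t_0$, depending only on $d$ and $\varepsilon$, such that for each even $K\ge d$, for $M$ large and $t\ge t_0$,
\[
\Var F\le\frac{CK}{\sqrt{\log(1/\varepsilon)}}+\frac{C_\varepsilon K}{\log K}.
\]
\end{proposition}

\begin{proof}
The proof has six steps.

\vspace{0.3cm}
\noindent\textit{Step 1: Strategy.} We cut each slab into cells, and summarize the noise in each cell by a label with a bounded number of values. Let $\cD$ be the $\sigma$-field generated by the positions of the cells and by the labels. Then
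\begin{equation}\label{split}
\Var F=\E\,\Var(F\mid\cD)+\Var\,\E[F\mid\cD].
\end{equation}
The first term is small because the labels almost determine the fields $Y_i$ along the path. The second is handled by (\ref{FS}).

\vspace{0.3cm}
\noindent\textit{Step 2: Cells and labels.} Take $h$ and $t_0$ from Lemma \ref{lem:cont} with $\varepsilon^2$ in place of $\varepsilon$, and with $1/h$ an integer. Take $A$ from Lemma \ref{lem:local} with $\varepsilon(1+1/h)^{-2d}$ in place of $\varepsilon$. Set $\Lambda=\lceil(A+1/\varepsilon)/\varepsilon\rceil$. Let $o_1,\ldots,o_K$ be independent uniform points of $\{0,\ldots,\Lambda-1\}^d$, independent of $\cM$. The \emph{cells} of the $i$-th slab are the sets
\[
D=((i-1)t,it]\times r\big(o_i+\Lambda k+[0,\Lambda)^d\big),\qquad k\in\Z^d .
\]
We call the second factor the \emph{base} of $D$.

For every $z\in h\Z^{2d}$ such that $N_z$ lies in the base of $D$, truncate $\hat Y_i(z)$ at $\pm1/\varepsilon$ and round it to $\varepsilon\Z$. The resulting list has at most $n=n(d,\varepsilon)$ possible values. Any value of probability less than $\varepsilon/n$ is replaced by the most likely one; this alters the list with probability at most $\varepsilon$. The outcome is the \emph{label} of $D$. Given the offsets $o_i$, the labels are independent, and take each of their values with probability at least $\varepsilon/n$.

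Call $\n=(\mathbf x,\mathbf y)$ \emph{short} if $|\mathbf x-\mathbf y|\le1/\varepsilon$. A short $\n$ is \emph{good} in the $i$-th slab if the following hold, and \emph{bad} otherwise:
\begin{itemize}
\item the sets $N_z$, for $z\in(\n+\square)\cap h\Z^{2d}$, lie in the base of a single cell, whose list was not altered;
\item $|Y_i(z)-\hat Y_i(z)|\le\varepsilon$ at all these points;
\item on $\n+\square$, we have $|Y_i|\le1/\varepsilon$, and $|Y_i(z)-Y_i(z')|\le\varepsilon$ whenever $|z-z'|_\infty\le h$.
\end{itemize}
By our choices, a short $\n$ is bad with probability at most $C\varepsilon$. If it is good, then on $\n+\square$ the field $Y_i$ is within $3\varepsilon$ of a function read from the label.

\vspace{0.3cm}
\noindent\textit{Step 3: The variance given the labels.} Conditionally on $\cD$, the slabs are independent. Let $Y_i'$ and $U_i'$ be built from a conditionally independent copy of the $i$-th slab. This copy has the same unconditional law as the original, and the pairs are independent for different $i$.

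Let $B$ be the number of indices $i$ for which $\n_i$ is not short, or is bad for one of the two copies. For all other indices, $|Y_i-Y_i'|\le6\varepsilon$. By (\ref{ES}), (\ref{change}) and the Cauchy--Schwarz inequality,
\[
\E\,\Var(F\mid\cD)\le\E\Big\la\sum_i(Y_i-Y_i')^2\Big\ra\le36\varepsilon^2K+\big(\E\la B\ra\big)^{1/2}\Big(\E\Big\la\sum_i(U_i+U_i')^4\Big\ra\Big)^{1/2}.
\]
The last expectation is at most $CK$, by Lemmas \ref{lem:greedy} and \ref{lem:energy}. At most $C\varepsilon^2\cE$ of the $\n_i$ fail to be short. To count the bad ones, let $V_i(\n)=\log(1/\varepsilon)$ if $\n$ is bad for one of the copies, and $V_i(\n)=0$ otherwise. Then $\|V_i(\n)\|\le C$, and the same two lemmas give $\E\la B\ra\le CK/\log(1/\varepsilon)$. Hence
\begin{equation}\label{first}
\E\,\Var(F\mid\cD)\le CK/\sqrt{\log(1/\varepsilon)} .
\end{equation}

\vspace{0.1cm}
\noindent\textit{Step 4: Averaging over shears.} By the Cameron--Martin formula, $v\mapsto F^v+K|v|^2/2$ is convex. Let $v\in[0,K^{-1/2}]^d$ and put $v'=K^{1/4}v$, so that $K|v|^2\le d$ and $K|v'|^2\le d\sqrt K$. Convexity on the segment $[-v',v']$ gives
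\[
|F^v-F|\le d+K^{-1/4}\big(|F^{v'}-F|+|F^{-v'}-F|+d\sqrt K\big).
\]
The variables $F^{\pm v'}$ have the law of $F$, so (\ref{diffusive}) implies $\|F^v-F\|_2\le CK^{1/4}$. Let $\tilde F$ be the average of $F^v$ over $v\in[0,K^{-1/2}]^d$. Then
\begin{equation}\label{average}
\Var\,\E[F\mid\cD]\le2\Var\,\E[\tilde F\mid\cD]+C\sqrt K .
\end{equation}
Since $\tilde F$ is independent of the offsets, it suffices to bound the last variance for fixed offsets. We fix them from now on.

\vspace{0.3cm}
\noindent\textit{Step 5: The influence of one cell.} Let $\cM'$ be an independent copy of $\cM$. For a cell $D$ in the $i$-th slab, a superscript $D$ means that $\cM$ is replaced by $\cM'$ inside $D$. Let $I_D$ be the event that the path comes within distance $r$ of the base of $D$ during the $i$-th slab. Fix $v$, and set
\[
\mu_D=\la\one_{I_D}\ra_v,\qquad J_D=1+|Y_i|+|Y_i^D| .
\]
Define $F^v_D$ by inserting $\one_{I_D^c}$ in the first expectation of (\ref{Fv}), and put $\Theta_D=F^v_D-(F^v_D)^D$. If $P^v(I_D)=1$, put $\Theta_D=0$ instead. We claim that
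\begin{equation}\label{influence}
\big(F^v-(F^v)^D\big)_+\le2\la\one_{I_D}J_D\ra_v+|\Theta_D| .
\end{equation}
If $\mu_D\le1/2$, this holds because $F^v-F^v_D=-\sigma^{-1}\log(1-\mu_D)\le2\mu_D$ and $(F^v)^D\ge(F_D^v)^D$. If $\mu_D>1/2$, we use the identity in (\ref{change}), which is valid for every $v$. Restricting its right-hand side to $I_D$ and applying Jensen's inequality gives
\[
F^v-(F^v)^D\le\log2+\big\la\,|Y_i-Y_i^D|\ \big|\ I_D\big\ra_v ,
\]
and (\ref{influence}) follows again.

We next bound the sum over the cells of a slab. Each $Y_i^D$ has the law of $Y_i$. By (\ref{union}), we may enlarge $U_i(\n)$, for $\n=(\mathbf x,\mathbf y)$, so that for every cell of the slab
\[
\sup_{\n+\square}|Y_i^D|\le U_i(\n)+C\log\big(2+r^{-1}\mathrm{dist}(r\mathbf x,\mbox{base of }D)\big).
\]
The enlarged fields still have norm at most $C$, and are still independent for different $i$. On $I_D$ we then have $J_D\le CU_i(1+|\Delta_i|+\osc_i)^{1/6}$. The number of cells in the slab for which $I_D$ occurs is at most $C(1+|\Delta_i|)(1+\osc_i)^d$.

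Let $\tilde\E$ be the expectation which also averages $v$ over $[0,K^{-1/2}]^d$, and define
\[
w_i=\tilde\E\big\la U_i^2(1+|\Delta_i|)^{4/3}(1+\osc_i)^{d+1}\big\ra_v\ge1 .
\]
Jensen's and Young's inequalities, with Lemma \ref{lem:osc}, give $w_i^{5/4}\le C\,\tilde\E\la|\Delta_i|^2+U_i^q\ra_v$ for some $q=q(d)$. Using Lemmas \ref{lem:greedy} and \ref{lem:energy} once more, we obtain
\begin{equation}\label{w}
\sum_{D\subset\,\mathrm{slab}\ i}\tilde\E\la\one_{I_D}J_D^2\ra_v\le Cw_i,\qquad\sum_{i=1}^Kw_i\le\sum_{i=1}^Kw_i^{5/4}\le CK .
\end{equation}

The terms $\Theta_D$ account for the long-range correlations. By the Gaussian Poincar\'e inequality in the noise of $D$,
\[
\E\,\Theta_D^2\le\frac2{\sigma^2}\,\E\iint_D\big\la\phi(b_s-y)^2\one_{|b_s-y|\ge r}\ \big|\ I_D^c\big\ra_v\,dy\,ds .
\]
When $\mu_D\le1/2$, the conditioning can be removed at the price of a factor $2$. The integrals for these cells then add up to at most $2\sigma^2\rho_t$ in each slab. When $\mu_D>1/2$, the integral is at most $\sigma^2\rho_t\le2\mu_D\sigma^2\rho_t$. By (\ref{w}) and (\ref{rho}), it follows that for $M$ large
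\begin{equation}\label{Theta}
\sum_D\tilde\E\,\Theta_D^2\le C\rho_tK\le1 .
\end{equation}

\vspace{0.1cm}
\noindent\textit{Step 6: Conclusion.} The average over $v$ makes each cell unlikely to be visited. Indeed, by shear invariance, the path under $\tilde\E\la\cdot\ra_v$ has the law of $b^0+a^v$, where $b^0$ has law $\E\la\cdot\ra$ and is independent of $v$.

Put $i_*=\min(i,K-i)$. During the $i$-th slab, $a^v/r$ stays within distance $1$ of $i_*v$, which is uniform on a cube of side $i_*/\sqrt K$. Given $b^0$, the event $I_D$ confines $i_*v$ to a set of volume at most $C\Lambda^d(1+|\Delta_i|)(1+\osc_i)^d$. Here $\Delta_i$ and $\osc_i$ refer to $b^0$; adding $a^v$ changes the first by at most $1$ and leaves the second unchanged. Consequently,
\[
\tilde\E\mu_D\le\min\big(1,C_\varepsilon w_iK^{-1/4}\big)\le C_\varepsilon w_i^{1/4}K^{-1/16}\qquad\mbox{if }i_*\ge K^{3/4}.
\]
We have $(\tilde\E\la\one_{I_D}J_D\ra_v)^2\le\tilde\E\mu_D\cdot\tilde\E\la\one_{I_D}J_D^2\ra_v$. Hence (\ref{w}) and H\"older's inequality give
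\begin{equation}\label{L1}
\sum_D\big(\tilde\E\la\one_{I_D}J_D\ra_v\big)^2\le C\sum_{i_*<K^{3/4}}w_i+C_\varepsilon K^{-1/16}\sum_iw_i^{5/4}\le C_\varepsilon K^{19/20}.
\end{equation}

Now consider $f=\E[\tilde F\mid\cD]$ as a function of the labels. Resampling the label of $D$ produces $f^D$, and $f-f^D$ is a conditional expectation of $\tilde F-\tilde F^D$. Each difference $F^v-(F^v)^D$ has a symmetric law. By Jensen's inequality and (\ref{influence})--(\ref{L1}),
\[
\sum_D\|f-f^D\|_2^2\le CK,\qquad\sum_D\|f-f^D\|_1^2\le C_\varepsilon K^{19/20}.
\]
Apply (\ref{FS}) with $\pi=\varepsilon/n$. Either $\Var f\le C_\varepsilon K^{39/40}$, or the logarithm in (\ref{FS}) is at least $(\log K)/40$. In both cases $\Var f\le C_\varepsilon K/\log K$. Together with (\ref{split}), (\ref{first}) and (\ref{average}), this proves the proposition.
\end{proof}

\subsection{Upper bound for the tails}

\begin{proof}[Proof of Proposition \ref{prop:gain}]
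Set $V=(F-\E F)/\sqrt K$; we must show that $\|V\|\le\delta$. Let $p\ge p_0\ge2$. We use the first bound in the minimum of (\ref{diffusive}) when $p\le K^{2/3}$, and the second otherwise. This gives
\[
\|V_+\|_p/p\le C\big(p_0^{-1/2}+K^{-1/6}\big).
\]
Fix $p_0$, depending only on $d$ and $\delta$, so that the right-hand side is at most $\delta/2$ for all large $K$.

By Proposition \ref{prop:var}, we can make $\|V\|_2$ as small as we wish by choosing first $\varepsilon$ and then $K$. Since $\|V_+\|_{2p_0}\le Cp_0$, interpolation between $L^2$ and $L^{2p_0}$ then ensures $\|V_+\|_{p_0}\le\delta/2$. Thus $\|V_+\|\le\delta/2$. Finally, $F$ is a convex functional of $\cM$, so (\ref{PV}) yields $\|V_-\|\le C\|V\|_2\le\delta/2$. The choices of $\varepsilon$, $K$ and $t_0$ have involved only $d$ and $\delta$.
\end{proof}

\section{The exponents}

\subsection{Upper bounds}

\begin{proposition}\label{prop:p2p}
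There is $\theta_d\in(0,1/2]$, depending only on $d$, such that if (\ref{H1}) holds with $\theta\le\theta_d$, then $\|X_{0,t}(0,0)\|\le C_\phi t^{\chi(\theta)}$ for all $t\ge1$.
\end{proposition}

\begin{proof}
Fix $\kappa\in(0,1]$, and let $M\ge1$ be the smallest number for which (\ref{S}) holds. We suppose that $M$ is large and derive a contradiction.

\vspace{0.3cm}
\noindent\textit{Step 1: Choice of the constants.} Let $S_t=\sup_\square|Y-\E Y|$ at the scale $t$, so that $\|S_t\|\le C$. Splitting the supremum in (\ref{double}) into cubes of side $r_t$, we get
\[
\frac{m(2t)-2m(t)}{\sigma_t}\le\frac d{M}+\sum_{\mathbf x\in\Z^d}\min\big(2\E S_t,\ Ce^{-c|\mathbf x|^2}\big).
\]
So there is $\varepsilon=\varepsilon(d)>0$ such that, for $M$ large,
\begin{equation}\label{implication}
\E S_t\le2\varepsilon\quad\Longrightarrow\quad m(2t)-2m(t)\le\sigma_t/12 .
\end{equation}
Take $h$ from Lemma \ref{lem:cont} for this $\varepsilon$, with $1/h$ an integer. Choose $\delta\le1/8$ with $2\delta(1+1/h)^{2d}\le\varepsilon$, and take $K$ from Proposition \ref{prop:gain}. Finally, choose $\theta_d\in(0,1/2]$ such that
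\[
K^{1/2-\chi(\theta_d)}\le2 .
\]
This is possible because $K$ depends only on $d$, and $\chi(\theta)\to1/2$ as $\theta\to0$.

\vspace{0.3cm}
\noindent\textit{Step 2: Improving the bound.} Let $\theta\le\theta_d$. For $t$ larger than some $t_1=t_1(d)$, Proposition \ref{prop:gain} and (\ref{scales}) give
\[
\|X_{0,t}(0,0)-m(t)\|\le\delta\sqrt K\sigma_{t/K}\le\delta K^{1/2-\chi}\sigma_t\le2\delta\sigma_t .
\]
We apply this at the $(1+1/h)^{2d}$ points of $\square\cap h\Z^{2d}$. With Lemma \ref{lem:cont}, and after increasing $t_1$, we find that $\E S_t\le2\varepsilon$ for all $t\ge t_1$. Then (\ref{implication}) and (\ref{tele}) show that
\[
|m(t)|\le\frac{\sigma_t}{12}\sum_{k\ge0}2^{-k-1}2^{2k/3}\le\frac{\sigma_t}4\qquad(t\ge t_1).
\]
Therefore $\|X_{0,t}(0,0)\|\le\sigma_t/2$ for $t\ge t_1$. The same is true for $1\le t\le t_1$ by Lemma \ref{lem:rough}, since $M$ is large. This contradicts the minimality of $M$.

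Hence $M\le C_\phi$, uniformly in $\kappa$. Letting $\kappa\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
We may assume $\theta\le\theta_d$. By Proposition \ref{prop:p2p}, condition (\ref{S}) holds with $\kappa=0$ and a fixed large $M$. Thus Section 3 applies with $\sigma=Mt^\chi$ and $r=\sqrt M\,t^\xi$.

Put $\gamma=b_t/r$, so that $Z_te^{-\lambda t}=E_b[e^{\sigma Y(0,\gamma)}]$. Under $P_b$, the variable $\sigma|\gamma|^2$ is chi-square with $d$ degrees of freedom. Lemma \ref{lem:osc} and (\ref{union}) give
\[
|Y(0,x)|+\log\la e^{c\,\osc}\ra^{(0,x)}\le\Xi+|x|^2/8 .
\]
As in Lemma \ref{lem:energy}, it follows that $|\log Z_t-\lambda t|\le\sigma\Xi$ and $\la e^{\sigma|\gamma|^2/4}\ra_t\le e^{\sigma\Xi}$. The first bound shows that $\lambda=p(\beta)$, and proves the first claim.

For the second claim, note that $\sup_{s\le t}|b_s|/r\le|\gamma|+\osc$. Conditioning on $\gamma$ and using $\sigma\ge1$, we get
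\[
\Big\la\exp\Big(c\sup_{s\le t}|b_s|/r\Big)\Big\ra_t\le e^{\Xi}.
\]
By Jensen's inequality, the left-hand side has expectation at most $2$ once $c$ is small enough. Markov's inequality ends the proof.
\end{proof}

\subsection{Lower bounds}\label{sec:lower}

From now on, all constants may depend on $\phi$, $\theta$, $c_0$ and $c_1$.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The upper bounds follow from Theorem \ref{thm:upper}. For the lower bounds, we compare two polymers which travel through distant parts of the medium.

\vspace{0.3cm}
\noindent\textit{Step 1: A test variable.} Let $R=t^\xi$, so that $tR^{-\theta}=t^{2\chi}$. Let $\psi$ be the uniform probability density on the ball of radius $R$ around the origin, and set
\[
\mathcal N=\int W(t,x)\psi(x)\,dx,\qquad g=Q*\psi .
\]
Since $\theta<d$, assumption (\ref{H2}) gives $c(R+|x|)^{-\theta}\le g(x)\le C(R+|x|)^{-\theta}$. In particular, $\Var\,\mathcal N\le Ct^{2\chi}$.

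For $v\in\R^d$, let $\Phi(v)$ be the value of $\log Z_t$ in the environment sheared by $a_s=vs$. Gaussian integration by parts and shear invariance yield
\[
\Cov(\Phi(v),\mathcal N)=\int_0^t\E\la g(b_s+vs)\ra_t\,ds .
\]

\vspace{0.1cm}
\noindent\textit{Step 2: Two distant polymers.} We know that $\E\la\sup_{s\le t}|b_s|\ra_t\le CR$. By Jensen's inequality, $\Cov(\Phi(0),\mathcal N)\ge ct^{2\chi}$.

Now take $|v|=AR/t$ with $A\ge1$. Except with probability $CA^{-1/2}$ under $\E\la\cdot\ra_t$, we have $|b_s+vs|\ge\sqrt AR/2$ for all $s\in[t/\sqrt A,t]$. Hence
\[
\Cov(\Phi(v),\mathcal N)\le C\big(A^{-1/2}+A^{-\theta/2}\big)t^{2\chi}.
\]
For a large fixed $A$, the Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{apart}
\|\Phi(0)-\Phi(v)\|_2\ge ct^\chi .
\end{equation}

\vspace{0.1cm}
\noindent\textit{Step 3: Conclusion.} Both variables in (\ref{apart}) have the law of $\log Z_t$, so $\Var(\log Z_t)\ge ct^{2\chi}$.

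Next, by the Cameron--Martin formula, $\Phi$ is smooth, and its gradient at any point is the value of $\la b_t\ra_t$ in the corresponding sheared environment. The law of this gradient does not depend on the point. Thus $\|\Phi(0)-\Phi(v)\|_2\le|v|\,\|\la b_t\ra_t\|_2$, and (\ref{apart}) implies
\[
\big(\E\la|b_t|^2\ra_t\big)^{1/2}\ge\|\la b_t\ra_t\|_2\ge c\,t^{\chi+1-\xi}=c\,t^{\xi}.
\]
The theorem is proved.
\end{proof}

\end{document}
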